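\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Pro}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\un}{\mathbf 1}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\cross}{\mathrm{Cross}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\numberwithin{equation}{section}
\title{The Weinrib--Halperin scaling relation\\ for planar Gaussian percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that level-set percolation of planar Gaussian fields with correlations of order $|x|^{-\alpha}$, such as the Cauchy fields, has correlation length of order $\ell^{-2/\alpha}$ at level $\ell$, for every $0<\alpha<3/2$. This is the exponent predicted by Weinrib and Halperin, in the whole predicted range. The main intermediate result is a lower bound with exponent $5/4$ on four-arm probabilities, uniform over monotone, colour-symmetric, finite-range models. It is obtained by adapting to dependent colourings an orthogonality identity from the recent proof of Cardy's formula for Voronoi percolation.
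\end{abstract}

\tableofcontents

\section{The model and the main result}

\subsection{Scaling relations in a random environment}

For Bernoulli percolation on a planar lattice, Kesten \cite{K} expressed the correlation length $L(p)$ through the critical four-arm probability. On the triangular lattice this probability has exponent $5/4$ \cite{S,SW}, which gives $L(p)=|p-1/2|^{-\nu+o(1)}$ with $\nu=4/3$.

Does this survive in a random environment? Vanneuville \cite{V} extended Kesten's relations to Voronoi percolation, and the preprint \cite{OAI} establishes Cardy's formula for that model. This agrees with Harris's criterion \cite{H} for short-range disorder. For correlations that decay like $|x|^{-\alpha}$, Weinrib and Halperin \cite{WH,W} predicted that
\[
\nu=2/\alpha\quad\text{if }\alpha<3/2,\qquad\qquad \nu=4/3\quad\text{if }\alpha\ge3/2 .
\]
Our goal is to prove the first of these two statements.

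\subsection{Strongly correlated Gaussian percolation}

\paragraph{A. The field.} Let $W$ be a white noise on $\R^2\times\R_+$ and let
\[
f(x)=\int q(x-y,u)\,W(dy,du),
\]
where $q\ge0$ is invariant in its first variable under the symmetries of the square. We assume that
\begin{itemize}
\item[i)] $\|\partial^k_xq(x,\cdot)\|_{L^2}\le C(1+|x|)^{-1-\alpha/2-|k|}$ for $|k|\le3$;
\item[ii)] the spectral density of $f$ is at least $c|k|^{\alpha-2}$ near the origin.
\end{itemize}
The standard example is the \textbf{Cauchy field}, with covariance $(1+\|x\|_2^2)^{-\alpha/2}$. For this field, $q(x,u)$ is a multiple of $u^{\alpha/4}\exp(-u/2-2u\|x\|_2^2)$.

\paragraph{B. Box crossings.} Under $\Pro_\ell$, the set $\{f>-\ell\}$ is black and its complement is white. The critical level is $0$ \cite{MRV}. Let $\cross(2R,R)$ be the event that a $2R\times R$ rectangle has a black lengthwise crossing. We will use the following form of the Russo--Seymour--Welsh (RSW) theorem, due to K\"ohler-Schindler and Tassion \cite{KT}: for a positively associated planar percolation model with the symmetries of $\Z^2$, the probability of crossing a rectangle of given shape the long way is at least $\psi(p)$, where $p$ is the probability of crossing it the short way and $\psi$ is a universal homeomorphism of $[0,1]$. It is written there for bond percolation, and holds with the same proof for site and continuum models.

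\paragraph{C. The correlation length.} For $\eps_0\in(0,1/2)$ and $\ell>0$, let
\[
L(\ell)=\inf\{R\ge1:\ \Pro_\ell[\cross(2R,R)]\ge1-\eps_0\}.
\]

\subsection{The main result}

\begin{thm}\label{t.main}
Let $0<\alpha<3/2$ and $\eps_0\in(0,1/2)$. There exists $C<\infty$ such that, for all $R\ge1$,
\[
\big|\Pro_\ell[\cross(2R,R)]-\Pro_0[\cross(2R,R)]\big|\le C|\ell|R^{\alpha/2},
\]
and $\Pro_\ell[\cross(2R,R)]\ge1-\eps_0$ whenever $\ell\ge CR^{-\alpha/2}$. In particular
\[
L(\ell)\asymp\ell^{-2/\alpha},\qquad \ell\in(0,1].
\]
\end{thm}

No smallness is assumed on the strength of the correlations. We prove nothing about $\alpha\ge3/2$.

\subsection{Earlier work}

The bound $\nu\ge2/\alpha$ follows from the Cameron--Martin formula. It is due to Muirhead and Severo \cite{MS}, whose large deviation estimates also support the equality when $\alpha\le1$. Muirhead \cite{M} proved that the phase transition is sharp, and \cite{BMR} explains the threshold $3/2$ heuristically. A Weinrib--Halperin exponent has been obtained for the metric graph free field in dimension three \cite{DPR}, from identities specific to that model. What is new in Theorem~\ref{t.main} is the upper bound on $L(\ell)$.

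Section~\ref{s.cardy} owes its plan to \cite{OAI}, which treats independent colours on a random triangulation. From there we take three ideas: the orthogonality identity for two defects, the vanishing of closed sums by summation over scales, and the principle that a functional with vanishing closed sums is linear. Loop configurations with defects come from \cite{KS}, and a heuristic extension to the Ising model is proposed in \cite{F}. The theorems of \cite{OAI} do not apply to dependent colours, and we prove everything that we need from this circle of ideas. Our arm estimates adapt arguments of Garban \cite{SS}, van den Berg and Nolin \cite{BN}, and Burton and Keane \cite{BK}.

\section{Strategy and organization of the paper}

\subsection{Some notations}

Distances are in the sup norm, $B(x,s)$ is a ball and $A(x;a,b)=B(x,b)\setminus B(x,a)$. We omit $x$ when $x=0$. For a square $S$, $kS$ is the concentric square $k$ times as large. The constants $c,C$ may change from line to line.

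We work on the triangulation obtained from $\Z^2$ by adding the centres of the faces, scaled by a mesh which is a power of $2$. Sites are identified with their dual cells. The dual edges that separate different colours form a set $\omega$, whose components are called \textbf{strands}. A \textbf{leg} of an annulus is an arc of a strand that crosses it. Let $\pi_k(a,b)$ be the supremum over $x$ of the probability that $A(x;a,b)$ has at least $k$ legs. Note that $j\ge2$ distinct crossing clusters of one colour give $2j$ legs.

A \textbf{quad} is a polygon with axis-parallel sides and dyadic vertices, with two disjoint boundary arcs called its ends. A quad $Q'$ is \textbf{easier} than $Q$ if some homeomorphism of the plane maps $Q$ to $[-2,2]\times[-1,1]$ and $Q'$ to $[-1,1]\times[-2,2]$, the ends being the vertical sides. A model has \textbf{box-crossing constant} $c_0$ at scale $s$ if each colour crosses each $2s\times s$ rectangle lengthwise with probability at least $c_0$.

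\subsection{Local models, surgery and algorithms}

\begin{defi}
A \textbf{local model} of range $r$ is a colouring $\sigma_u=F_u((\xi_y)_{|y-u|\le r})\in\{\pm1\}$. The noise $(\xi_y)$ is an i.i.d.\ family in $\R^{\mathbb N}$ indexed by the scaled lattice $\Z^2$. The maps $F_u$ are periodic, with a period which is a power of $2$ and at most $r$, and the law of $\sigma$ has the symmetries of the square. The model is \textbf{monotone} if the law of $\xi_0$ is positively associated and the $F_u$ are increasing. It is \textbf{symmetric} if $-\xi_0$ has the law of $\xi_0$ and the $F_u$ are odd.
\end{defi}

We have no Markov property and no uniform finite energy. They are replaced by the following device. In a monotone model, let $G$ be an increasing event that depends on finitely many $\xi_y$. By the FKG inequality and Strassen's theorem, some Markov kernel increases these $\xi_y$, leaves the others unchanged, and maps $\Pro$ to $\Pro[\,\cdot\mid G]$. We call it a black \textbf{surgery}. It keeps black sites black, and it multiplies any bound on the density of a law with respect to $\Pro$ by $1/\Pro[G]$, its \textbf{cost}. White surgeries are defined in the same way.

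Surgeries can be composed, and their costs multiply. They can also be chosen from a finite list according to the configuration, and then their costs add. If a surgery of cost $C$ maps an event $E$ into $E'$, then $\Pro[E]\le C\Pro[E']$. Using circuits in a chain of thin overlapping annuli, RSW lets us \textbf{draw} a curve of either colour along a given polygonal line, with a given precision, at bounded cost.

\begin{lem}\label{l.alg}
Split the noise into blocks $T$. Consider an algorithm that reveals blocks one at a time, and reveals $T$ with probability $d_T$.
\begin{itemize}
\item[i)] \cite{OS} If it determines $Z$, and each event $G_T$ depends only on $T$, then $\sum_T|\Cov(Z,\un_{G_T})|\le\|Z\|_2(\sum_Td_T)^{1/2}$.
\item[ii)] \cite{OSSS} If it determines an event $G$, then $|\Cov(Z,\un_G)|\le\sum_Td_T\,\E|Z-Z^T|$ for every $Z$, where $Z^T$ is obtained by resampling $T$.
\end{itemize}
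\end{lem}

For i), note that only revealed blocks contribute, and that the sum of the variables $\pm(\un_{G_T}-\Pro[G_T])$ over revealed blocks is a martingale.

\subsection{The four-tube estimate}

Let $\Gamma_1=\{|x_2|\le x_1/4\}$, and let $\Gamma_2,\Gamma_3,\Gamma_4$ be its successive rotations by $\pi/2$. Colour $i$ is black for odd $i$ and white for even $i$. Put
\[
U_i(a,b)=A(2a,b/2)\cup\big(\Gamma_i\cap A(a,b)\big).
\]
The event $\Link(a,b)$ is that, for each $i$, a path of colour $i$ in $U_i(a,b)$ crosses $A(1.1a,0.9b)$. An \textbf{$i$-tube} between $a$ and $b$ is a quad in the interior of $U_i(a,b)$ with an end strictly on each side of $A(1.1a,0.9b)$.

Links can be \textbf{glued} at bounded cost. To turn $\Link(a,b)\cap\Link(b,b')$ into $\Link(a,b')$, we perform surgeries for the crossings of three rectangles per cone. Two of them cross the cone, at radii $3b/4$ and $3b/2$, and the third joins the first two.

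\begin{prop}[Four-tube estimate]\label{p.tubes}
Let $c_0>0$. There exists $c_1>0$ such that, for each $\gamma>0$, there are arbitrarily large $K$ with the following property. There exist $\Lambda<\infty$ and finite families $\cQ_i$ of $i$-tubes between $1$ and $K$ such that, in every monotone local model of range at most $1/\Lambda$ with box-crossing constant $c_0$ at all scales in $[1/\Lambda,\Lambda]$,
\[
\Pro\big[\text{for each $i$, some $Q\in\cQ_i$ is crossed by colour $i$}\big]\ge K^{-2+c_1}.
\]
If the model is also symmetric, this probability is at least $K^{-5/4-\gamma}$.
\end{prop}

\subsection{Some ideas of proof and interdependence of the sections}

The mean of $f$ over a box of size $R$ fluctuates by $R^{-\alpha/2}$. Suppose that crossings do not feel a change of level of this size, over many consecutive scales. At these scales $f$ then behaves like a finite-range truncation of itself. By Proposition~\ref{p.tubes}, its sensitivity to the level grows like $R^{3/4}$, which is faster than $R^{\alpha/2}$. So insensitivity cannot last long. We know nothing about the truncated field below its range, and this is why Proposition~\ref{p.tubes} has to be uniform in the model.

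Section~\ref{s.main} deduces Theorem~\ref{t.main} from Proposition~\ref{p.tubes}. Section~\ref{s.arms} contains arm estimates. Section~\ref{s.tubes} deduces Proposition~\ref{p.tubes} from Cardy's formula at most scales. The proof of that formula uses Section~\ref{s.arms} but not Section~\ref{s.tubes}. It is the longest, and comes last.

\section{Proof of the scaling relation}\label{s.main}

We sample $f$ on a lattice of small mesh. No constant depends on the mesh, so the theorem follows by letting it tend to $0$. Write $\eps_s=s^{-\alpha/2}$.

Let $f_r$ be the field with kernel $q\chi(\cdot/r)$, where $\chi$ is a smooth symmetric cutoff supported in $B(1/2)$ and equal to $1$ near $0$. Take for $\xi_y$ the integrals of all the relevant nonnegative kernels against the noise of the cell of $y$. These are associated by Pitt's theorem \cite{P}. So the level sets of $f_r$ are monotone local models. At level $0$ they are symmetric, with a universal box-crossing constant.

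By i) and the Sobolev inequality, for $s\ge r\ge1$ the part of $f-f_r$ that comes from the noise in a set $Z\subset\R^2$ has expected supremum over $B(s)$ at most
\begin{equation}\label{e.trunc}
C(s/r)\Big(\int_Z\max(s,|y|)^{-2-\alpha}dy\Big)^{1/2},
\end{equation}
where $C(s/r)$ depends only on the ratio.

By ii), if $h^0\ge0$ is a Schwartz function whose Fourier transform has small support, then $\eps_sh^0(\cdot/s)$ has bounded Cameron--Martin norm for $s\ge1$. We can take $h^0\ge1$ on any given box. This gives the first inequality of Theorem~\ref{t.main}.

\subsection{An upper bound on four arms}

Let $g$ be a stationary Gaussian field, let $h\ge0$, and let $R=Ns$ with $N$ large. Let $J(\ell)$ be the following event: a path in $\{g+h\ge\ell\}$ joins $\Gamma_1\setminus B(0.9R)$ to $\Gamma_3\setminus B(0.9R)$, a path in $\{g-h\le\ell\}$ joins $\Gamma_2\setminus B(0.9R)$ to $\Gamma_4\setminus B(0.9R)$, and outside $B(R/2)$ each path stays in its own two cones.

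\begin{lem}\label{l.count}
Assume that $h$ has Cameron--Martin norm at most $C_0$ and that $\sum_{z\in s\Z^2}h(\cdot-z)\le C_0\eps_s$. Then, for each $\gamma>0$,
\[
\int\Pro[J(\ell)]\,d\ell\le C(C_0,\gamma)\,\eps_sN^{-2+\gamma}.
\]
\end{lem}

\begin{proof}
Let $T(g)$ be the maximum, over left-right crossings of $B(0.8R)$, of the minimum of $g$. It is attained at an a.s.\ unique site $x^*(g)$. For $z\in s\Z^2\cap B(R/20)$, put $h_z=h(\cdot-z)$. The translate of $J(\ell)$ by $z$ implies $T(g-h_z)\le\ell\le T(g+h_z)$. Hence the integral is at most
\[
\E[T(g+h_z)-T(g-h_z)]=\int_{-1}^1\E\big[h_z(x^*(g+th_z))\big]dt\le C\eps_s\big(\E[h_z(x^*(g))]/\eps_s\big)^{1-\gamma/2},
\]
by the Cameron--Martin formula and H\"older's inequality. For some $z$ the last expectation is at most $C\eps_sN^{-2}$.
\end{proof}

\subsection{Sensitive scales have bounded gaps}

Fix $\gamma>0$ with $5/4+\alpha/2+4\gamma<2$, and apply Proposition~\ref{p.tubes} with $K$ large. To each tube $Q$ associate an easier tube $Q'$. Let $\cQ$ consist of these pairs $(Q,Q')$, and of pairs in which $Q'$ is one of the twelve gluing rectangles at radius $1$. We then choose, in this order, $\theta$ small, $\eta$ small and $M$ large.

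A scale $s=K^j$ is \textbf{sensitive} if, for some $(Q,Q')\in\cQ$,
\[
\Pro\big[sQ\text{ is crossed in }\{f\ge-M\eps_s\}\text{ and }sQ'\text{ is not crossed in }\{f>M\eps_s\}\big]\ge\theta .
\]
By \eqref{e.trunc}, we may assume that $|f-f_{\eta s}|\le M\eps_s/2$ on $B(K^2s)$ with probability at least $1-\theta/2$, whenever $\eta s\ge1$. Taking $M$ large also makes the first scale with $\eta s\ge1$ sensitive.

\step{A sensitive scale gives a seed.} With probability at least $\theta/2$, a path in $\{f_{\eta s}\ge-2M\eps_s\}$ crosses $sQ$, and a path in $\{f_{\eta s}\le2M\eps_s\}$ separates the ends of $sQ'$. The two quads form a plus sign. So we can draw curves for the sign of $f_{\eta s}$, of the right colours, that cut across its four branches and continue into the four cones. We obtain a \textbf{seed}: a path in $\{f_{\eta s}\ge-2M\eps_s\}$ between $\Gamma_1$ and $\Gamma_3$, and a path in $\{f_{\eta s}\le2M\eps_s\}$ between $\Gamma_2$ and $\Gamma_4$. They end at distance $0.9K^2s$, and they stay in their cones outside $B(K^2s/2)$. The probability of a seed is bounded below independently of $s$ and $M$.

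\step{An insensitive scale gives a robust link.} Call a path \textbf{robust} if $f_{\eta s}>M\eps_s/2$ on it (black case) or $f_{\eta s}<-M\eps_s/2$ on it (white case). If $s$ is not sensitive then, except with probability $4\theta|\cQ|$, each crossing of an $sQ$ for the sign of $f_{\eta s}$ comes with a robust crossing of $sQ'$. So for $\theta$ small, $\Link(s,Ks)$ is realized by robust paths with probability at least $K^{-5/4-\gamma}/2$. Moreover, robust gluing at radius $s$ has a universal cost.

\begin{prop}\label{p.gaps}
There exists $n$ such that, if $s$ is sensitive, so is one of $K^2s,\dots,K^{n+1}s$.
\end{prop}

\begin{proof}
Suppose not. Put $s_0=s$, $s_j=K^{j+1}s$ for $j\ge1$, and $R=s_{n+1}$. The seed and the robust events $\Link(s_j,s_{j+1})$, $1\le j\le n$, are independent. Condition on all of them and glue them robustly. For $K$ large, the resulting law $\mathbb Q$ has density at most $CK^{(5/4+2\gamma)n}$, with $C$ independent of $n$.

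We now control the truncation errors under $\mathbb Q$. Split the noise into the zones $B(s_1)$, $A(s_i,s_{i+1})$ for $1\le i\le n$, and $B(R)^c$, numbered from $0$ to $n+1$. Let $e_{ij}$ be the supremum over $B(s_{j+1})$ of the contribution of zone $i$ to $|f-f_{\eta s_j}|$. By \eqref{e.trunc}, $\E[e_{ij}]\le CK^{-\alpha|i-j|/2}\eps_{s_j}$. Hence
\[
Y_i=\sum_jK^{\alpha|i-j|/4}e_{ij}/\eps_{s_j}
\]
has bounded expectation. Under $\mathbb Q$, the $Y_i$ are $3$-dependent, and the noise of each zone has a density bounded independently of $M$. By the Lov\'asz local lemma, there is $M'$, independent of $M$, such that all the $Y_i$ are at most $M'$ with $\mathbb Q$-probability at least $2^{-n-2}$. If $M$ is large compared with $M'$, then on this event $|f-f_{\eta s_j}|\le M\eps_{s_j}/4$ on $B(s_{j+1})$ for all $j$.

On this event, $f$ has the right sign and $|f|\ge\eps_R$ on all the robust paths. On the two paths of the seed, $f\ge-3M\eps_s$ and $f\le3M\eps_s$ respectively. Take $h=4M\eps_sh^0(\cdot/s)$ with $h^0\ge1$ on $B(K^2)$. Then $J(\ell)$ holds for all $|\ell|\le\eps_R$, and Lemma~\ref{l.count} gives
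\[
cK^{-(5/4+3\gamma)n}K^{-\alpha n/2}\le CK^{-(2-\gamma)n}.
\]
This is false for large $n$.
\end{proof}

\subsection{From a sensitive scale to likely crossings}

Let $s$ be sensitive. Let $g=f_{\eta s}+\eps_sg'$, where $g'$ is an independent field of unit variance, obtained by convolving a white noise with a nonnegative symmetric bump of radius $\eta s/2$. A suitable multiple of the convolution of this bump with $\un_{B(2K^2s)}$ is a function $h$ as in Lemma~\ref{l.count}, which exceeds any prescribed multiple of $\eps_s$ on $B(K^2s)$.

Let $R=Ns$. Suppose that $\{g>-\eps_s\}$ crosses a $2R\times R$ rectangle lengthwise with probability less than $1-\eps_0/2$. Since $g$ has finite range, the usual finite-size criterion shows that short-way white crossings have probability at least $c(\eps_0)$ at all scales between $C\eta s$ and $R$. By RSW, the colourings $\{g>\ell\}$, $\ell\in[-\eps_s,0]$, have a common box-crossing constant at these scales.

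Glue the seed to consecutive links at level $\ell$. We use the first bound of Proposition~\ref{p.tubes}, with a large ratio, for all but a bounded number of scales, and RSW for the remaining ones. This gives $\Pro[J(\ell)]\ge cN^{-2+c_1/2}$ for all these $\ell$. By Lemma~\ref{l.count}, $N$ is smaller than some $N_0$.

By Proposition~\ref{p.gaps}, every large $R$ can be written $Ns$ with $s$ sensitive and $N_0\le N\le K^{n+1}N_0$. By \eqref{e.trunc}, $|f-g|\le C\eps_s$ on the rectangle with probability at least $1-\eps_0/2$. So $\Pro_\ell[\cross(2R,R)]\ge1-\eps_0$ for $\ell=(C+1)\eps_s\asymp R^{-\alpha/2}$. Bounded values of $R$ are covered by increasing $C$. This proves Theorem~\ref{t.main}.\hfill$\square$

\section{Estimates on arm events}\label{s.arms}

From now on we consider a sequence of monotone local models, of range $r\to0$, with box-crossing constant $c_0$ at all scales in $[r,1/r]$. The index of the sequence is omitted. ``With high probability'' (w.h.p.) and $o(1)$ refer to this sequence. Constants depend only on $c_0$ unless stated otherwise.

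\subsection{Regular sequences}

Nothing so far prevents an interface from being escorted by a huge number of thin parallel strands. We first remove such strands.

\begin{prop}\label{p.reg}
There are $w\to0$ and local models of range $o(w)$, symmetric if the given ones are, with the following properties.
\begin{itemize}
\item[i)] They can be coupled with the given models so that w.h.p.\ any fixed quad has the same crossings in both. They have box-crossing constant $c_0/2$ at scales in $[w,1/w]$.
\item[ii)] Except with probability smaller than any power of $w$, they agree on $B(w^{-2})$ with monotone local models.
\item[iii)] For $w\le a\le b/2\le1/w$, the number of legs of $A(x;a,2a)$ has bounded moments of all orders, and
\[
\pi_2(a,b)\le C(a/b)^c,\quad c(a/b)^{2-c}\le\pi_4(a,b)\le C(a/b)^{1+c},\quad\pi_6(a,b)\le C(a/b)^{2+c}.
\]
\end{itemize}
\end{prop}

We call such a sequence \textbf{regular}. By ii), surgery remains available. The exceptional event never matters, because all the counts below are bounded by a power of $1/w$.

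\begin{proof}
\step{Step 1: sprinkling.} Give i.i.d.\ marks, uniform in $[-1,1]$, to independent random lattice points, of density $\kappa r^{-2}$ with $\kappa\le r^{3/4}$. A site within distance $r$ of some marks takes the sign of the one with largest modulus. The resulting model $\sigma^\kappa$ is monotone. It inherits RSW up to scale $r^{3/4}$, since marks are rare at these scales.

Take a quad of fixed shape and size $s\le1/r$. Exploring the white clusters of one side reveals at most $C(s/r)^{2-2c}$ blocks of size $O(r)$ on average. If a box of radius $r$ in the bulk is pivotal, a black circuit drawn around it produces a crossing, and a white circuit prevents one. Apply Lemma~\ref{l.alg} i) to these circuit events, for boundedly many tilings by blocks, and use the one-arm bound near the boundary. The expected number of pivotal boxes, in a grid of mesh $r$, is then at most $C(s/r)^{1-c}$, uniformly in $\kappa$.

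Adding the marks one at a time, we see that the crossing changes with probability at most $C\kappa(s/r)^{1-c}$. We take $\kappa=r^{1-c/2}$, and we take powers of two $s_0\asymp r^{c/3}$ and $w\asymp r^{c/4}$. Then this probability is $o(1)$ for $s\le C/w$.

\step{Step 2: a polynomial bound on the number of legs.} Let $S$ be a square of side $s_0$, and consider the legs of $\sigma$ in $3S\setminus S$. A grid of mesh comparable to $r$ splits them into at most $r^{-2}$ groups of consecutive legs with no grid point between them. The legs of a group cross each grid edge with the same parity. Each of them crosses every grid circuit around $S$ an odd number of times. So they all cross $cs_0/r$ common, well separated edges. Each such edge is covered by a mark with probability at least $c\kappa$, independently.

Except with probability $r^{-2}\exp(-c\kappa s_0/r)$, every leg of $\sigma^\kappa$ therefore touches a marked region. That region is a union of $O(m^2)$ monochromatic rectangles, where $m$ is the number of marks nearby, and a connected monochromatic set touches at most two legs. So there are at most $r^{-10}$ legs, except with superpolynomially small probability.

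Our final model is obtained by painting each square $S$ of the grid $s_0\Z^2$ for which this bound fails, with an independent fair colour. It satisfies i) and ii). In this model the number of legs of any annulus of width at least $10s_0$ in $B(w^{-2})$ is deterministically at most $r^{-C}$.

\step{Step 3: moments.} Let $n(s)$ be the maximum over $x$ of the expected number of legs of $A(x;s,2s)$. Let $Z$ be the number of black clusters of $B(10s)$ that join $B(4s)$ to $\partial B(10s)$. It is a decreasing function of the colours in $B(3s)$. Up to $1$, it is at most the minimum of the numbers of legs of three independent annuli. So $\|Z\|_2\le C+Cn(s/10)$.

Tile $B(2s)$ by squares $T$ of side $s/k\ge Cs_0$. Let $n_T$ be the number of black clusters of $B(10s)$ that meet $T$ and $\partial B(10s)$. Drawing a black circuit around $T$ decreases $Z$ by at least $n_T-1$. Exploring inwards from $\partial B(3s)$, Lemma~\ref{l.alg} i) gives
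\begin{equation}\label{e.nT}
\sum_T\E[(n_T-1)_+]\le Ck^{1-c}\|Z\|_2 .
\end{equation}
Each cluster that joins $B(s)$ to $\partial B(10s)$ meets at least $ck$ squares $T$. So the expected number of these clusters is at most $Ck+Ck^{-c}\|Z\|_2$. Covering the middle of a larger annulus by translates of $B(s)$, we get
\[
n(100s)\le Ck+Ck^{-c}n(s/10).
\]
We fix $k$ large and iterate, starting from Step 2. This gives $n(s)\le C$ for $s\ge\sqrt{s_0w}$. Higher moments follow, because the number of legs is at most the minimum over any number of independent sub-annuli. Independence also gives, for the number $N$ of legs of $A(x;a,b)$ and any $m$,
\begin{equation}\label{e.mult}
\E[N^m;N\ge k]\le C_m\pi_k(4a,b).
\end{equation}

\step{Step 4: two and four legs.} The bound on $\pi_2$ is RSW. If four legs go from $T$ to $\partial B(10s)$, then $n_T\ge2$ for one of the two colours. So \eqref{e.nT} and periodicity give the upper bound on $\pi_4$.

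For the lower bound, let $G$ be the event of a black circuit in $A(s/2,s)$. By RSW, with probability at least $c$ two distinct black clusters join $B(s/2)$ to $\partial B(10s)$. Surgery then gives $|\Cov(Z,\un_G)|\ge c$. Resampling a block of size $s/k$ changes $Z$ only if four legs leave its neighbourhood, and by at most their number. So Lemma~\ref{l.alg} ii) and \eqref{e.mult} give $c\le Ck^{2-c}\pi_4(Cs/k,s)$.

\step{Step 5: six legs.} Fix $R$. Call \emph{leaves} the black clusters of $A(3R,10R)$ that cross it. A \emph{centre} of three leaves in the same black cluster of $B(10R)$ is a connected black set that meets every black path in $B(10R)$ between two of them. Two centres of the same three leaves intersect. Otherwise, two of the leaves would reach the same centre first, and would be connected while avoiding the other.

Call $(x,b)$ \emph{fine} if $A(x;3b,4b)$ has at most $m$ crossing black clusters and no point of $\partial B(x,2b)$ has four legs from distance $tb$ to $b/2$. By Steps 3 and 4, we can fix $m$ and $t$ so that this fails with probability at most $1/200$.

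Suppose that $x\in B(R)$, that $(x,b)$ is fine, and that $A(x;b,20R)$ has six legs. Put $a_i=2b+itb/(10m)$ for $0\le i\le m+1$. Consider those crossing clusters of $A(x;3b,4b)$ that are joined to $\partial B(x,a_i)$ inside $B(x,4b)$. For some $i$, this set is the same for $a_i$ and $a_{i+1}$. Draw two black circuits in $A(x;a_i,a_{i+1})$, at distance $t'b$ from each other. We look at the three leaves reached by the three black arms.
\begin{itemize}
\item The black cluster of the circuits in $B(x,4b)$ is a centre. Indeed, the white arms force any path between two of these leaves to enter $B(x,a_{i+1})$. By the choice of $i$, that path is joined to the circuits inside $B(x,4b)$.
\item No set of diameter less than $t'b$ is a centre. Such a connected black set misses one circuit. It also meets at most one of the three black arms, stopped at radius $a_i$: near the ring this is because $(x,b)$ is fine, and elsewhere the white arms separate them.
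\end{itemize}
For given leaves, these two properties hold for boundedly many pairs $(x,b)$ with $b$ dyadic and $x\in b\Z^2$. The number of leaves has a bounded third moment. Hence
\[
\sum_b(R/b)^2\,\Pro[A(b,20R)\text{ has six legs and }(0,b)\text{ is fine}]\le C.
\]
By considering the first fine scale among $b,8b,64b,\dots$, we can remove the word ``fine''. So, for a large constant $k$, every $R$ admits $b\in[2^{-k}R,R/100]$ with $\pi_6(b,20R)\le10^{-4}(b/R)^2$. Iterating with $b/40$ in place of $R$ gives the last bound.
\end{proof}

We will often use two consequences of iii), for $s$ fixed. The probability that some point of a given segment has four legs from distance $t$ to $s$ is at most $C_st^c$. The same holds for six legs and the points of a given box.

\subsection{Tips, corridors and pockets}

A point or path is \textbf{clear} of a set if it is at distance more than $w$ from it. A \textbf{face} of the set is a connected component of the clear points.

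\begin{lem}\label{l.tip}
Call \emph{tip} a highest (or lowest) point of an arc of a strand, whose two ends are at distance at least $s$ from this point. A horizontal strip of length $s$ and width $t\ge w$ contains a tip with probability at most $Ct/s$. The same holds in the other direction.
\end{lem}

\begin{proof}
A tip in $B(z,s/4)$ is at the extreme height of a strand of $B(z,s/2)$ which crosses $A(z;s/4,s/2)$. So the expected number of heights of tips in this box is bounded. Conclude by periodicity.
\end{proof}

\begin{lem}\label{l.corr}
Let $\gamma$ be a simple curve crossing a topological annulus, and let $\Sigma$ be a closed set disjoint from $\gamma$. Let $\mathcal A_0$ be a compact set at distance more than $t$ from the boundary. Then one of the following holds.
\begin{itemize}
\item[a)] Some crossing, in the same component of $\Sigma^c$ as $\gamma$, is at distance more than $t$ from $\Sigma$ while it is in $\mathcal A_0$.
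\item[b)] Some $z\in\mathcal A_0$ is within distance $t$ of two points of $\Sigma$ which lie on opposite sides of a lift of $\gamma$ to the universal cover.
\end{itemize}
\end{lem}

\begin{proof}
In the cover, thicken by $t$, inside $\mathcal A_0$, the part of $\Sigma$ on the left of $\gamma$ and the part on its right. If b) fails, the two closed sets so obtained are disjoint, and $\gamma$ can be rerouted around their components.
\end{proof}

When $\gamma$ and $\Sigma$ consist of strands of size at least $s$, b) produces six legs from distance $O(t)$ to $cs$.

An annulus is \textbf{clean} if it contains four concentric annuli with dyadic radii, separated from each other by factors $2$, none of which has four legs. A greedy choice shows that an unclean annulus is covered, up to boundedly many dyadic scales, by four annuli with four legs each. So
\begin{equation}\label{e.clean}
\Pro[A(x;a,b)\text{ is not clean}]\le C(a/b)^{1+c}.
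\end{equation}

\begin{lem}\label{l.pocket}
Let $\cW$ be a union of white clusters, none of them contained in $A(x;a,b)$. Suppose that two different components of the clear part of this annulus cross it. Then there are two radii such that each concentric sub-annulus, at distance $3w$ from these radii and from the boundary, is crossed by two white clusters at mutual distance more than $w$. In a symmetric model, the probability that such a $\cW$ exists is at most $C(a/b)^{2+c}$.
\end{lem}

\begin{proof}
Two clear crossings cut the annulus into two sectors. In each of them, $\cW$ comes within $w$ of every concentric circle, and each piece of $\cW$ reaches the inner or the outer boundary. So pieces coming from the two boundaries reach a common radius, up to $2w$. This proves the first claim.

Consider two given sets at distance more than $w$. The events that they are clusters of an annulus are independent. So by symmetry we may change the colour of one of them without changing the probability. A black and a white crossing cluster that are not adjacent force six legs. Sum over the pairs of sets, apply \eqref{e.mult}, and sum over the dyadic scales of the two radii.
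\end{proof}

The first argument also shows that the number of faces of $\cW$ of diameter at least $s$ that meet a given box is tight.

\section{Proof of the four-tube estimate}\label{s.tubes}

Let $\mathrm{Cardy}(Q)$ be the limit of the crossing probability of $Q$ for critical percolation on the triangular lattice \cite{S}. The following is proved in Section~\ref{s.cardy}.

\begin{prop}\label{p.cardy}
For each quad $Q$ and $\eps>0$ there is $M_0$ such that, for $M\ge M_0$, every symmetric regular sequence eventually satisfies
\[
\#\{0\le j\le M:\ |\Pro[2^jQ\text{ is crossed}]-\mathrm{Cardy}(Q)|>\eps\}\le\eps M.
\]
\end{prop}

\begin{lem}\label{l.54}
For $\gamma>0$ and $K$ large, there are finitely many quads and a tolerance with the following property. If a symmetric regular sequence satisfies Cardy's formula for these quads within this tolerance, then eventually $\pi_4(2,K)\ge K^{-5/4-\gamma}$.
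\end{lem}

\begin{proof}
Tile $B(K)$ by bricks of size $t$, as in a brick wall. Mark the left column and the bricks met by the white clusters of the left side. If the right column is unmarked, let $V$ be its component among the unmarked bricks. For each possible value $V_0$, the event $\{V\supset V_0\}$ is the absence of a white crossing of one quad. So by M\"obius inversion, $\Pro[V=V_0]$ is a fixed linear combination of crossing probabilities. The event $\{V=V_0\}$ depends only on the colours outside $V_0$ and next to its boundary.

Suppose that the component of the left side in $B(K)\setminus V_0$ meets $B(1)$, and that the marked bricks bordering $V_0$ reach $B(1)$. Let $V_1$ be the component of the right side in $V_0\setminus B(1)$. Consider the maximal arcs $I$ of $\partial V_1\cap B(2)$ that touch $B(1)$. Each defines a quad $(V_1,I)$, whose other end is the right side. We shrink this quad slightly, away from the part of $\partial V_0$ inside $B(K)$. A white crossing of it is then independent of $\{V=V_0\}$, and together these events give two distinct white clusters from $B(2)$ to $\partial B(K)$. Thus $\pi_4(2,K)$ is at least
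\[
\sum_{V_0}\Pro[V=V_0]\,\max_I\Pro[(V_1,I)\text{ has a white crossing}],
\]
up to an arbitrarily small error. It is enough to bound this sum for Bernoulli percolation on the triangular lattice, in the scaling limit.

In that model, the white clusters of the left and right sides are distinct and both meet $B(1/2)$ with probability $K^{-5/4+o(1)}$, by \cite{SW} and arm separation \cite{K,N}. On this event, outside a set whose probability tends to $0$ with $t$, some white path from the right side reaches $B(1)$ through unmarked bricks. This is the usual consequence of the six-arm bound and of the half-plane three-arm bound \cite{CN}. If the marked bricks bordering $V$ do not reach $B(1)$, the left cluster encloses $B(1)$, so no such path exists. Finally, the number of arcs $I$ is bounded in terms of the numbers of crossing clusters of the two halves of $A(1,2)$. It exceeds $K^{\gamma/2}$ with probability at most $K^{-2}$. The lemma follows.
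\end{proof}

\begin{lem}\label{l.link}
For $\gamma>0$ and $K$ large, every regular sequence eventually satisfies $\Pro[\Link(1,K)]\ge K^{-\gamma}\pi_4(2,K)$.
\end{lem}

\begin{proof}
Call a dyadic radius $b$ good if no point of $\partial B(b)$ has four legs from distance $tb$ to $b/4$. Let $\gamma'$ be small. For $t$ small, the probability that there is no good radius in $[8,K^{\gamma'}]$, or none in $[K^{1-\gamma'},K/8]$, is at most $K^{-3}\ll\pi_4(2,K)$.

Take four consecutive legs, and for each of them a sub-arc between two good circles. The endpoints of each sub-arc are at distance at least $tb$ from the other legs, where $b$ is the radius concerned. Draw small circuits of colour $i$ around both endpoints of the $i$th sub-arc. They are joined by its side of colour $i$. Then draw curves from these circuits to the cones, outside the annulus between the two circles, and continue along the axes. The total cost is at most $C(t)K^{C\gamma'}$.
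\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.tubes}]
By contradiction and Proposition~\ref{p.reg} i), it is enough to prove the bounds eventually along every regular sequence, with $K$ and the $\cQ_i$ independent of the sequence.

Let $K_1$ be a large power of $2$ and $K=16K_1^m$. By Lemma~\ref{l.link}, each event $\Link(4K_1^j,4K_1^{j+1})$ has probability at least $K_1^{-2+c}$. In the symmetric case, if $m$ is large, Proposition~\ref{p.cardy} and Lemma~\ref{l.54} improve this to $K_1^{-5/4-\gamma/4}$ for all but $\gamma m/8$ values of $j<m$. Glue these links, and extend them along the axes to radii $1$ and $K$. We get the required probability for four paths that lie well inside the regions $U_i(1,K)$.

If the $t$-neighbourhood of one path surrounds the origin, two of its points are within distance $2t$ across the three other paths. This gives six legs, and has probability less than $K^{-3}$ for $t$ small. Otherwise, a filled grid neighbourhood of the $i$th path is an $i$-tube that it crosses. These tubes belong to a finite family.
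\end{proof}

\section{Cardy's formula at most scales}\label{s.cardy}

We fix a symmetric regular sequence. A scale $\delta$ tends to $0$ \textbf{slowly} if the errors which are $o(1)$ for fixed $\delta$ remain smaller than every power of $\delta$. All these errors are uniform, so such scales exist by a diagonal argument. Put $\tau=e^{2i\pi/3}$.

\subsection{Twists}

Fix a periodic set of points inside dual edges, one per period cell. Functions of these points are extended to the plane as step functions. A \textbf{cut} $\lambda$ is a dual path starting from such a point, its \textbf{twist}. Define $\sigma^\lambda_u$ by applying $F_u$ to the variables $\pm\xi_y$, where the sign is the parity of the crossings of $\lambda$ with a fixed short path from $u$ to $y$. Let $\omega^\lambda$ be the symmetric difference of $\lambda$ and the interfaces of $\sigma^\lambda$.

Two cuts with the same endpoints differ by the boundary of a set of sites. Since $F_u$ is odd, reversing the noise on this set turns one configuration into the other. We call this a \textbf{change of gauge}. It has the following consequences.
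\begin{itemize}
\item The law of $\omega^\lambda$ depends only on the endpoints of $\lambda$. One strand ends at each of them.
\item In a disc away from the endpoints, $\omega^\lambda$ has the law of $\omega$.
\item If $\lambda$ is clear of a set $L$ of edges, then $L\subset\omega^\lambda$ if and only if $L\subset\omega$.
\end{itemize}

\begin{lem}\label{l.odd}
For even $k$ and fixed $a,b$, an annulus $A(x;a,b)$ around a single twist has at least $k+1$ legs with probability at most $C\pi_k(8a,b/2)+o(1)$.
\end{lem}

\begin{proof}
By Lemma~\ref{l.corr}, applied to the last leg, w.h.p.\ some path crosses $A(x;3a/2,2b/3)$ clear of the first $k$ legs. Consider a $k$-tuple of crossings of $A(x;2a,b/2)$ for which such a path exists. Using that path as a cut, we see that the tuple is occupied with the same probability as in $\omega$. Sum over the tuples and use \eqref{e.mult}.
\end{proof}

\paragraph{The observable.} Let $\Omega$ be a polygon with three counterclockwise marked points $a,b,c$. Colour its exterior black, and use cuts in $\overline\Omega$ with endpoints $x,a,b,c$. Let $H_a(x)$ be the probability that the strand from $x$ ends at $a$. Then $H_a+H_b+H_c=1$.

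With endpoints $b,c$ only, we get our model with white boundary condition on the arc $bc$ and black elsewhere, up to changes within distance $w$ of $b$ and $c$. Let $L$ be the strand from $b$ to $c$. Let $C_a$ be the set of points joined to $a$ in $\overline\Omega$ by a path clear of $L$.

\begin{lem}\label{l.bdry}
With four endpoints, w.h.p., if the strand from $x$ ends at $a$ then $x\in C_a$. Consequently $H_a(x)=\Pro[x\in C_a]+o(1)$, the right side being computed with two endpoints.
\end{lem}

\begin{proof}
Let $\gamma$ be the strand from $x$. By Lemma~\ref{l.odd} and RSW, with probability close to $1$, only one strand comes close to each of $x,a,b,c$, and no large interface of the interior comes close to another vertex. Apply Lemma~\ref{l.corr} with $t=w$, taking for $\Sigma$ the union of $L$ and of a copy of $\partial\Omega$ pushed slightly outwards and opened at $a$.

Consider a point $z$ as in b). If $z$ is at distance at least $d$ from $\partial\Omega$, it has six legs up to distance $d/2$. Otherwise $\gamma$ shields a piece of $L$ from the boundary in a ball of macroscopic size. This piece is an interface of the interior that comes within $2d$ of a side without touching it. By RSW it moves away from the side in both directions, so it has a tip within distance $2d$ of the side. By Lemma~\ref{l.tip}, this is unlikely for $d$ small.

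For the last claim, sum over the values of $L$ such that $x\in C_a$, using a cut clear of $L$.
\end{proof}

\subsection{Charged operators}

Let $K$ be a large power of $2$ and let $\delta=Ku$. Consider a twist in $B(x,u)$. Suppose that $A(x;9u,\delta/2)$ has exactly three legs, numbered counterclockwise modulo $3$. The strand from the twist leaves by one of them, the \textbf{label}, and the two others are joined inside. Let $\mathcal F$ be generated by the noise outside $B(x,8u)$. The pairing of strands outside $B(x,\delta/2)$ is determined by $\mathcal F$ and the label.

\begin{defi}
A \textbf{charged operator} at scale $\delta$ is a periodic family $(W_x)$ of gauge-invariant functions of the twisted noise in $B(x,\delta)$. It is bounded by a fixed constant and vanishes unless there are exactly three legs as above. Moreover
\[
\E[W_x\un_{\{\mathrm{label}=k\}}\mid\mathcal F]=\psi_k,\qquad\text{where }\psi_{k+1}=\tau\psi_k .
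\]
For a set $L$ of edges, we put $W_x(L)=W_x$ if $L$ contains the two unlabelled legs, and $W_x(L)=0$ otherwise.
\end{defi}

Let $\mathbf H=(H_a+\tau^{-1}H_b+\tau^{-2}H_c)/3$. The next result expands its increments in charged operators.

\begin{prop}\label{p.dec}
There exist $K$ and $\beta<1/K$ with the following property. Let $\delta_0\to0$ slowly, put $\delta_j=K^j\delta_0$, and let $e$ be a coordinate vector. There are charged operators $W^j$ at scale $\delta_j$, not depending on $\Omega$, such that whenever $B(x,2\delta_J)\subset\Omega$,
\[
\mathbf H(x+\delta_0e)-\mathbf H(x)=\sum_{j=1}^J\beta^{j-1}\,\E[W^j_x(L)]+O(\beta^J).
\]
Here $\E$ refers to the endpoints $x,a,b,c$, and $L$ is the strand from $b$ to $c$ (empty if there is none).
\end{prop}

\begin{proof}
Let $p_k=\Pro[\mathrm{label}=k\mid\mathcal F]$, the twist being at $x$. Call the scale $\delta$ \emph{good} if $A(x;9u,\delta/2)$ has exactly three legs and $\min_kp_k\ge\eps$. Call it \emph{bad} if it is not good and $A(x;2u,\delta)$ has at least three legs. We claim that $K$ and $\eps$ can be chosen so that $\Pro[\mathrm{bad}]\le\beta<1/K$.

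By Lemma~\ref{l.odd}, five legs have probability at most $CK^{-1-c}+o(1)$. So assume that there are exactly three legs and that they extend across $A(x;2u,\delta)$. Fix $k$. Lemma~\ref{l.corr} gives, except with probability $C_Kt^c$, a crossing of $A(x;3u,2\delta/3)$ in the sector of leg $k$, at distance $tu$ from the two other legs. Take a cut along it, from a finite list. In this gauge the two other legs are interfaces, and their sides facing leg $k$ have the same colour.

Draw a curve of this colour around $x$, inside $A(x;3u,7u)$, from one side of the cut to the other. With these two sides, it forms a path that crosses no strand and separates leg $k$ from the other two. By parity, the label is now $k$, and the noise outside $B(x,8u)$ is unchanged. So the probability that $p_k<\eps$ in this situation is at most $C(K,t)\Pro[p_{\mathrm{label}}<\eps]\le3C(K,t)\eps$. This proves the claim.

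Couple the twists $x$ and $x+\delta_0e$ so that the configurations agree outside $B(x,2\delta_0)$. If some scale is neither good nor bad, it has a single leg, and the two strands end at the same point. The events that the scales $\delta_j$ are bad are independent. Decompose according to the first scale $\delta_j$ which is not bad. When this scale is good, let $\psi_k$ be the conditional expectation, given its $\sigma$-field $\mathcal F$, of
\[
\un_{\{\delta_1,\dots,\delta_{j-1}\text{ are bad}\}}\big(\un_{\{\text{label of }x+\delta_0e\text{ is }k\}}-\un_{\{\text{label of }x\text{ is }k\}}\big).
\]
These real numbers have sum zero and modulus at most $\beta^{j-1}$. So $\psi=\psi^++\overline{\psi^+}$ with $\psi^+_{k+1}=\tau\psi^+_k$. We set $W^j_x=\beta^{1-j}\psi^+_{\mathrm{label}}/p_{\mathrm{label}}$ when the scale is good, and $W^j_x=0$ otherwise.

If two of the legs are joined outside, the end of the strand does not depend on the label, and $L$ does not contain the unlabelled legs. Both sides of the identity then receive no contribution. Otherwise, legs $k,k+1,k+2$ lead to $a,b,c$ for some $k$. The contribution to the increment of $\mathbf H$ is then $\psi_k^+$, and so is the contribution to $\beta^{j-1}\E[W^j_x(L)]$.
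\end{proof}

\subsection{Orthogonality}

Fix a charged operator at a scale $\delta$ which is fixed or tends to $0$ slowly. Let $L$ be a union of strands of $\omega$. Let $\lambda$ be a cut from $x$ to the outside of $B(x,2\delta)$, clear of $L$. For each possible value of $L$, define
\[
\varphi_x(L,\lambda)=\E\big[W_x(L)\ \big|\ \xi_y:\ \mathrm{dist}(y,L)\le w/2\big],
\]
where $W_x$ is evaluated with the cut $\lambda$. This quantity is bounded, vanishes unless $L$ has legs in $A(x;9u,\delta/2)$, and depends only on data in $B(x,2\delta)$. Let $C$ be the face of $L$ containing $x$. By a change of gauge away from $L$, $\varphi_x(L,\lambda)$ depends on $\lambda$ only through the component of $C\setminus B(x,2\delta)$ in which it ends.

For a loop $L\subset B(1/w)$ and a face $C$ of $L$, aim the cut at a point of $C$ farthest from $x$, and put
\[
\Phi_{L,C}(g)=\delta^{-1}\int_Cg(x)\varphi_x\,dx .
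\]
Here $\varphi_x=0$ if $C\subset B(x,2\delta)$. We identify sets with their indicator functions.

\begin{prop}\label{p.bessel}
For every square $S$ with side between $\delta$ and $1/\delta$, we have $\E\sum_{L,C}|\Phi_{L,C}(S)|^2\le C|S|$.
\end{prop}

\begin{proof}
Let $G_{xy}=\E\sum_{L,C}\un_{\{x,y\in C\}}\varphi_x\overline{\varphi_y}$. The moment bound gives $|G_{xy}|\le C$. It is enough to show that $|G_{xy}|\le C(\delta/|x-y|)^{2+c}+o(1)$ for $|x-y|\ge10\delta$.

With twists at $x$ and $y$, we have
\begin{equation}\label{e.orth}
\E\sum_LW_x(L)\overline{W_y(L)}=o(1).
\end{equation}
Indeed, w.h.p.\ the relevant strands stay in $B(1/w)$. Condition on the noise outside the two inner balls, so that the two labels are independent. A loop can contain the unlabelled legs at both points only if the three legs at $x$ lead to the three legs at $y$. By planarity this matching is $k\mapsto m-k$ for some $m$, and the loop exists exactly when the labels match. The conditional expectation is therefore $\sum_k\psi_k\overline{\psi'_{m-k}}$, a multiple of $\sum_k\tau^{2k}=0$.

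By Lemma~\ref{l.odd}, with probability close to $1$ this loop does not come close to $x$ or $y$. Lemma~\ref{l.corr}, applied to the strand from $x$ to $y$, then shows that w.h.p.\ these points are in the same face of $L$. For each such $L$, choose a cut $\lambda$ in this face. The event $\{L\subset\omega^\lambda\}$ equals $\{L\subset\omega\}$ and is determined by the noise near $L$. Given that noise, $W_x(L)$ and $W_y(L)$ are independent.

So, up to $o(1)$, the left side of \eqref{e.orth} is $G_{xy}$ with the cut from $x$ aimed at $y$ and the cut from $y$ aimed at $x$. Aiming at the farthest point instead changes $\varphi_x$ only if two components of $C\setminus B(x,2\delta)$ reach distance $|x-y|$. Lemma~\ref{l.pocket} and the moment bound give the required estimate for this error, and likewise at $y$.
\end{proof}

We need a version that is uniform in the boundary conditions. A \textbf{pair} in a box $U$ consists of a union $\cW$ of white clusters of $U$ and a union $C$ of faces of $\cW$ in $U$, all of which reach $\partial U$. We define $\Phi_{\cW,C}$ as above. For $x\in C$ we take any cut in $C$ from $x$ to $\partial U$. We take for $L$ any union of strands of $\partial\cW$ reaching $\partial U$ that contains the boundary of the component of $x$ in $U\setminus\cW$.

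Suppose that a clean annulus in $U$ surrounds the $2\delta$-neighbourhood of a square $S$. Then \emph{all the pairs that contribute to $S$ have the same set $C\cap S$ and the same values $\varphi_x$ on it, and these are determined by the noise inside the outer boundary of this annulus.} Indeed, the outermost of the four sub-annuli leaves room for only one large white cluster and one strand. By Lemma~\ref{l.pocket}, only one clear component crosses the three others.

By \eqref{e.clean}, the points $x$ for which $A(x;5\delta,s)$ is unclean have expected area $O(\delta^{1+c})$, for fixed $s$. So their contribution to $\Phi$ tends to $0$ with $\delta$. We call them \textbf{negligible}.

\begin{lem}\label{l.N}
There exist $k_0$ and $p>1$ such that, for each dyadic square $S$ of side $s\in[\delta,1]$, there is a function $N_S$ of the noise in $2k_0S$ with $\|N_S\|_p\le Cs$ and $|\Phi_{\cW,C}(S)|\le N_S$ for every pair in $k_0S$.
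\end{lem}

\begin{proof}
Call a dyadic square $S'$ \emph{simple} if $k_0S'\setminus9S'$ is clean. Let $Y_{S'}$ be the common value of $\Phi_{\cW,C}(S')$ over the pairs in $k_0S'$ that contribute, or $0$ if there is none. It is a function of the noise near $k_0S'$. W.h.p.\ it equals $\Phi_{L,C}(S')$ for an actual loop and one of its faces. So $\|Y_{S'}\|_2\le Cs'$ by Proposition~\ref{p.bessel}, where $s'$ is the side of $S'$.

Let $N_S$ be the sum of $|Y_{S'}|$ over the maximal simple sub-squares of side at least $\delta$, plus $C/\delta$ times the remaining area. For $S'$ to be maximal, its ancestors must be non-simple. Consider ancestors whose sizes are spaced by a factor $k_0$. By \eqref{e.clean}, for $k_0$ large, they give an event that is independent of $Y_{S'}$ and has probability at most $C(s'/s)^{1+c}$. Hence
\[
\|N_S\|_p\le C\sum_{s'\le s}(s/s')^2(s'/s)^{(1+c)/p}s'\le Cs\qquad\text{if }p<1+c .\qedhere
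\]
\end{proof}

\subsection{Vanishing closed sums imply linearity}

Let $\delta\to0$ slowly. We say that \textbf{closed sums vanish} if, for each $s>0$, the sum of $|\Phi_{L,C}(1)|^2$ over the faces $C\subset B(1/s)$ of diameter at least $s$ tends to $0$ in probability. This property is preserved by surgeries of bounded cost.

\begin{prop}\label{p.rigid}
If closed sums vanish then, along a subsequence, there are $m_1,m_2\in\mathbb C$, bounded by a constant, with the following property. For each dyadic rectangle $A$ in the interior of a box $D$, and any random pair $(\cW,C)$ in $D$,
\[
\Phi_{\cW,C}(A)-\int_{\partial A\cap C}(m_1dx_1+m_2dx_2)\longrightarrow0\quad\text{in }L^1 .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{l.N}, convergence in probability is enough. The idea is to close $C\cap A$ by artificial walls along $\partial A$. We use dyadic parameters $\eta\ll\eps'\ll\eps$. We first take the limit along the sequence, and then let $\eta$, $\eps'$ and $\eps$ tend to $0$ in this order. Put $\rho=\eta^{c'}$, with $c'$ so small that, with probability tending to $1$, no point of $\partial A$ has four legs from distance $50\eta$ to $\rho$.

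\step{Step 1: a shielded wall.} Fix a small constant $t$. Along a horizontal line, draw a white \emph{wall} in the strip $|x_2|\le t\eta$ and two black \emph{shields} in the strips $|x_2\pm\eta|\le t\eta$. We use an $\eta$-periodic family of circuit surgeries, performed in boundedly many rounds of disjoint ones. The resulting noise is $\eta$-periodic in law and $O(\eta)$-dependent. It has bounded density on each box of size $O(\eta)$.

Cut the strip $|x_2|\le4\eta$ into columns of width $\eta$. In the box of radius $\rho$ around column $j$, consider the pair formed by the cluster of the wall and the face containing the line $x_2=3\eta$. Let $X_j$ be its value on the column. The sequence $(X_j)$ is stationary and $O(\rho/\eta)$-dependent, and $\|X_j\|_p\le C\eta$. By the law of large numbers, its sum over any bounded interval is $\E[X_j]/\eta$ times the length, with an error that is uniformly small in probability. Along subsequences, $\E[X_j]/\eta$ converges to a bounded \emph{slope}. There is one slope for each of the four sides of a horizontal or vertical wall.

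\step{Step 2: the wall forgets its ends.} A \emph{barrier} is an arc of the original configuration with the following properties. It crosses a box of width $\eta$ from height $-\eta/2$ to height $2\eta$. After first reaching the strip of the upper shield, it crosses this strip before returning to the strip of the wall. By RSW and Lemma~\ref{l.tip}, for $t$ small, each such box contains a barrier with probability at least $c$. So, with probability tending to $1$, every column has three well separated barriers on each side within distance $\rho$.

Cut a barrier just before it first reaches the strip of the shield. The white side of the first part survives the surgeries and meets the wall. The black side of the second part survives and meets the shield. Therefore a white path which passes a barrier above the wall is joined to the wall at that barrier. So the white cluster of the wall is locally determined.

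Now let a clear path start in the column, above the wall, and run past two barriers below height $3\eta$. Between these barriers, the cluster of the wall lies entirely below the path. Hence a vertical segment coming down from height $3\eta$ reaches the path while remaining clear. So a point of the column above the wall lies in a large face if and only if it is joined locally to the line $x_2=3\eta$.

Thus, whatever happens beyond distance $\rho$, only the face of this line contributes on the upper side, and it contributes $X_j$ up to negligible points.

Build a shielded wall along the whole boundary of a rectangle. The closed sum of its inner face vanishes. The corners contribute $o(1)$, by the estimate of Step 5 below. Using two aspect ratios, we see that opposite sides have opposite slopes. We define $m_1,m_2$ so that the inner slopes along $\partial A$ are given by $-(m_1dx_1+m_2dx_2)$.

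\step{Step 3: cutting $C$.} If $\cW$ stays at distance more than $10\eta$ from $\partial A$, it misses $A$, and both terms of the statement vanish up to a small error. Otherwise, mark the points of $\partial A\cap\eta\Z^2$ within $10\eta$ of $\cW$. A \emph{chord} is an arc of $\partial A$ of length more than $\eps'$ between two consecutive marked points.

Build a shielded wall along each chord. Then draw a white circuit of radius $20\eta$ around each of its ends, which joins the wall to $\cW$. The total cost depends only on $\eta$. Let $\cW'$ be the union of the new white clusters of $D$ that meet $\cW$. It contains $\cW$, since the shields avoid $\cW$.

Outside the shields and the end circuits, a white path was already white. If it starts near the end of a chord and avoids $\cW$, it has diameter at most $2\rho$, by the choice of $\rho$. So $\cW'\setminus\cW$ lies between the shields or within $10\rho$ of the ends of the chords.

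Let $A^-$ and $A^+$ be obtained by shrinking and enlarging $A$ by $\eps$. Call \emph{pieces} the faces of $\cW'$ that meet $C\cap A^-$. They have diameter at least $\eps/2$, and their number is tight. We claim that they are contained in $A^+$, with probability tending to $1$.

Otherwise, a path clear of $\cW'$ crosses the annulus $A^+\setminus A^-$. Lift it to the universal cover. Assign each marked point to the left or to the right of the lift, according to its nearest point of $\cW$. Two consecutive marked points have different sides. If they bound a chord, its wall meets the path, which is absurd. If not, a point of $\partial A$ has four legs from distance $2\eps'$ to $\eps/2$, which is unlikely. This proves the claim.

\step{Step 4: the pieces have vanishing sums.} Draw a white circuit in $D$ around $A^+$, at distance about $\eps$ from it. Its cluster $\cW''$ contains the part of $\cW'$ near $A^+$. Choose $s$ with $w\ll s$ and $s^c\ll\delta$, so that w.h.p.\ the points within distance $s$ of large clusters have area $o(\delta)$. Pieces made only of such points can be ignored.

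Consider another piece $C'$, and a point $x\in C'$ at distance at least $s$ from $\cW'$. Suppose that $\cW''$ had a point outside $\cW'$ within distance $w$ of $C'$. A clear path from $x$, continued by a white path, would then reach the circuit. Since $C'$ itself does not reach the circuit, Lemma~\ref{l.corr} would give a point within $O(w)$ of three locally distinct large white clusters. W.h.p.\ there is no such point.

So $C'$ is a face of an actual loop. Since closed sums vanish, $\Phi_{\cW',C'}(1)=o(1)$, up to negligible points.

\step{Step 5: counting the contributions.} We sum this relation over the pieces. The region $A^-$ contributes $\Phi_{\cW,C}(A^-)$, up to negligible points.

Tile $A^+\setminus A^-$ by dyadic squares $S$ whose side $s\ge\eta$ is comparable to the maximum of $\eta$ and a small multiple of $\mathrm{dist}(S,\partial A)$. Squares that are not of size $O(\eta)$ do not see the surgeries. The others see one of boundedly many local patterns, each of bounded density. So Lemma~\ref{l.N} gives variables $N^*_S$, defined without reference to the choice of chords, that bound the contribution of $S$ and satisfy $\|N_S^*\|_p\le Cs$. Three kinds of squares contribute.
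\begin{itemize}
\item Squares such that $3S$ meets $\cW$. By the one-arm bound and H\"older's inequality, the expected sum of their $N_S^*$ is at most $C\sum_{s\le\eps}s^c\le C\eps^c$. The same estimate controls $\Phi_{\cW,C}(A\setminus A^-)$.
\item Squares within $20\rho$ of a corner or of the end of a chord. For a given position, their sum has $L^p$ norm at most $C\rho\log(1/\eta)$. Its maximum over the $C/\rho$ positions is thus $O(\rho^{1-1/p}\log(1/\eta))$ in $L^p$. There are at most $C/\eps'$ ends.
\item Columns along the chords. By Step 2, each side of a chord that borders a piece contributes its slope times its length, up to $o(1)$.
\end{itemize}
Take a chord in $C$ that has a point at distance more than $3\eps$ from $\cW$. Its inner side borders a piece. Its outer side borders a face that leaves $A^+$, and so is not a piece. The other chords in $C$, and the rest of $\partial A\cap C$, lie within $3\eps$ of $\cW$. Their expected length is at most $C\eps^c$. Adding everything up gives the statement.
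\end{proof}

\subsection{Proof of Proposition~\ref{p.cardy}}

Suppose that the proposition fails. A diagonal argument gives a symmetric regular sequence, a quad $Q$, integers $M\to\infty$ and a slow scale $\delta_0\ll2^{-2M}$, such that Cardy's formula for $2^jQ$ fails by more than $\eps$ for at least $\eps M$ values of $j\le M$.

Fix one of the operators of Proposition~\ref{p.dec}. Let $e_j$ be $4^{-j}$ times the expected sum of $|\Phi_{L,C}(1)|^2$ over the faces that meet $B(2^j)$ and have diameter in $[2^j,2^{j+1})$. Apply Proposition~\ref{p.bessel} to a square much larger than $2^{2M}$, keeping only the faces inside it. By periodicity,
\[
\sum_{|j|\le3M/2}e_j\le C.
\]
So we can choose a failing value of $j$ near which all these terms tend to $0$, simultaneously for the countably many operators. We rescale so that $2^j=1$. Then closed sums vanish for all the operators, and Cardy's formula fails for $Q$.

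By RSW, the functions $\Pro[x\in C_a]$ are asymptotically equicontinuous inside $\Omega$. By Lemma~\ref{l.bdry}, along a subsequence $H_a,H_b,H_c$ and $\mathbf H$ converge locally uniformly, for every polygon with dyadic data. We write $h_a,h_b,h_c$ and $\mathbf h$ for the limits.

Let $\cW$ be the white cluster of the arc $bc$. By Lemma~\ref{l.bdry} and a cut clear of $L$,
\[
\E[W^j_x(L)]=\E[\un_{\{x\in C_a\}}\varphi^j_x]+o(1).
\]
Integrate Proposition~\ref{p.dec} over a small dyadic rectangle $A\subset\Omega$, taking $\delta_J$ of fixed small order. We get
\[
\int_A\frac{\mathbf H(x+\delta_0e)-\mathbf H(x)}{\delta_0}\,dx=\sum_{j=1}^JK(K\beta)^{j-1}\,\E\big[\Phi^j_{\cW,C_a}(A)\big]+o(1).
\]
By Lemma~\ref{l.N}, the expectations are bounded, and $K\beta<1$. We may thus apply Proposition~\ref{p.rigid} term by term. By Green's formula, in the sense of distributions,
\[
\nabla\mathbf h=\mathsf M\,\nabla h_a ,
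\]
where the complex $2\times2$ matrix $\mathsf M$ depends neither on $\Omega$ nor on the marked points.

Now $h_a=1/3+\mathbf h+\overline{\mathbf h}$, and rotating the labels multiplies $\mathbf h$ by $\tau$. Comparing the three rotations gives
\[
\mathsf M\nabla\mathbf h=\nabla\mathbf h,\qquad\mathsf M\nabla\overline{\mathbf h}=0 .
\]
By RSW, $h_a$ tends to $0$ on the closed arc $bc$, and similarly for $h_b$ and $h_c$. So $\mathbf h$ is not constant, and $\mathsf M$ has eigenvalues $1$ and $0$. Hence $\nabla\mathbf h$ lies in a fixed complex line. This line is invariant under rotation by $\pi/2$, as we see by rotating $\Omega$. It is therefore spanned by $(1,i)$ or by $(1,-i)$, which means that $\mathbf h$ is holomorphic or antiholomorphic.

It is a proper map from $\Omega$ to an equilateral triangle, and it sends each of the three arcs into a side. So it has degree one, and it is Smirnov's conformal map \cite{S}.

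Finally, let $d$ be a point of the arc $ab$. A white crossing from $bc$ to $ad$ separates $a$ from the points near $d$, unless it comes close to $d$. So its probability is at most $1-h_a(d)+o(1)=h_b(d)+o(1)$. In the same way, a white crossing from $ca$ to $db$ has probability at most $h_a(d)+o(1)$. By duality and colour symmetry, these two probabilities add up to $1+o(1)$. So both bounds are equalities. This is Cardy's formula, in Carleson's form, for the quad $(\Omega;a,d,b,c)$. Taking this quad to be $Q$ gives a contradiction.\hfill$\square$

\end{document}
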